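\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\OPTS}{\mathrm{OPT}^{\circ}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}

\begin{document}

\title{Via a Truncated LP Relaxation:\\
Approximation Schemes for Stochastic Scheduling\\
with Arbitrary Distributions and Few Extra Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider non-preemptive scheduling of $n$ jobs with independent random processing times and release dates on $m$ identical machines, to minimize the expected total weighted completion time. We assume nothing about the distributions beyond finite means. For all fixed $m$ and $\varepsilon>0$, we compute in polynomial time a policy for $m+1$ machines that costs at most $1+\varepsilon$ times the optimum $\OPT(m)$ over all adaptive policies for $m$ machines. If $m$ is part of the input, $O(m^{9/10})$ extra machines suffice. Both results follow from stronger bounds for policies that use only $m$ machines: we achieve cost $\OPT(m)+\varepsilon\,\OPT(m-1)$ for fixed $m$, and $\OPT(m)+O(m^{-1/10})\,\OPT(m-\lceil m^{9/10}\rceil)$ for large $m$. In particular, for every set of jobs and all but $O(M^{9/10}\log n)$ values of $m\le M$, we obtain a performance guarantee of $1+O(m^{-1/10})$ without any extra machine.
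\end{abstract}

\section{Introduction}

Minimizing the expected total weighted completion time on parallel machines, written $P\vert r_j\vert\E[\sum w_jC_j]$, is a central problem of stochastic scheduling. There are $m$ identical machines and a set $N$ of $n$ jobs. Job $j$ has a weight $w_j>0$, a release date $r_j\ge0$, and a random processing time $P_j\ge0$ with mean $0<\mu_j<\infty$. The processing times are independent. Their distributions are known, but a realization is observed only by running the job, and jobs cannot be interrupted. A \emph{policy} starts jobs one at a time on the basis of what it has observed so far \cite{MRW}; it may randomize and may leave machines idle. Its \emph{cost} is $\sum_jw_j\E[C_j]$, where $C_j$ is the completion time of job $j$. We write $\OPT(m)$ for the infimum of the cost over all policies for $m$ machines. Computing this value is \#P-hard even for unit weights and two-point distributions \cite{MPUZ}.

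\smallskip

\noindent\textbf{Guarantees that depend on the variance:} Most known results assume that $\mathrm{Var}[P_j]\le\Delta\mu_j^2$ for all jobs. M\"ohring, Schulz, and Uetz \cite{MSU} derived guarantees of order $\Delta$ from an LP in completion-time variables. With release dates, Schulz \cite{Schulz} obtained $2+\Delta$. Without release dates, attention has focused on WSEPT, which list-schedules the jobs by non-increasing $w_j/\mu_j$. After an improvement by J\"ager and Skutella \cite{JS}, von Aspern, Schulz, and Vairo \cite{ASV} recently proved the asymptotically tight guarantee $O(\sqrt\Delta)$ for this rule, using a new LP with a supermodular right-hand side. They single out distribution-independent guarantees for the weighted problem as a major open question.

\smallskip

\noindent\textbf{Distribution-independent guarantees:} For unit weights and no release dates, Im, Moseley, and Pruhs \cite{IMP} gave an $O(\log^2n+m\log n)$-approximation. They also obtained a constant factor with $(1+\varepsilon)m$ machines, provided that $m=\Omega(\log n)$. This is the earlier result closest to ours. Later work concerns Bernoulli jobs of unit weight, which take either time zero or one fixed size. For these, Gupta, Moseley, and Zhou \cite{GMZ} achieved $\widetilde O(\sqrt m)$, Antoniadis, Hoeksma, Schewior, and Uetz \cite{AHSU} gave a PTAS for a constant number of sizes, and Hwang \cite{Hwang} gave a quasi-polynomial-time approximation scheme. A known obstacle is that $\OPT(m)$ can be extremely sensitive to $m$ \cite{GMZ}.

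\smallskip

\noindent\textbf{Approximation schemes:} The deterministic problem has a PTAS, due to Skutella and Woeginger \cite{SW} and, with release dates, to Afrati et al.\ \cite{Afrati}. We follow these papers in cutting an instance into well-separated scales. For stochastic knapsack and related problems, Bhalgat, Goel, and Khanna \cite{BGK} introduced policies that adapt only between blocks of items. Li and Yuan \cite{LY} and Fu, Li, and Xu \cite{FLX} combined such policies with Poisson approximation. We use both ideas, as well as the independent rounding of time-indexed LPs of Skutella, Sviridenko, and Uetz \cite{SSU}.

\smallskip

\noindent\textbf{New results:} We show that sensitivity to the number of machines is the only obstacle to near-optimal scheduling. Our guarantees allow arbitrary distributions, weights, and release dates.

First, for fixed $m\ge2$ and $\varepsilon>0$, we compute in polynomial time a policy for $m$ machines of cost at most
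$$\OPT(m)+\varepsilon\,\OPT(m-1).$$

Second, for large $m$, we compute in polynomial time a policy for $m$ machines of cost at most
$$\OPT(m)+O(m^{-1/10})\,\OPT\big(m-\lceil m^{9/10}\rceil\big).$$

Third, we derive multiplicative guarantees. There is an efficient approximation scheme that uses one extra machine if $m$ is fixed, and $O(m^{9/10})$ extra machines in general. We know of no earlier guarantee of $1+\varepsilon$ for arbitrary distributions, with or without extra machines. Moreover, no extra machine is needed for almost all $m$ beyond a polylogarithmic threshold. We do not obtain a constant factor for all instances without extra machines.

Section~\ref{sec:lp} introduces the LP relaxation on which both algorithms rest. Section~\ref{sec:many} treats many machines, and Section~\ref{sec:few} treats a fixed number of machines. Section~\ref{sec:further} contains the multiplicative guarantees.

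\section{An LP Relaxation for Arbitrary Distributions}\label{sec:lp}

For $T>0$ and $A\subseteq N$, let
$$q_j(T)=\Pr[P_j>T],\qquad v_j(T)=\E[\min\{P_j,T\}],\qquad Z_A(T)=|\{j\in A:P_j>T\}|.$$
We assume that $\mu_j$, $q_j(T)$, and $v_j(T)$ are rational and can be evaluated in polynomial time for rational $T$, as is the case for explicitly listed distributions. We write $\poly$ for a polynomial of absolute degree in the input length, $(y)_+=\max\{y,0\}$, and $\mu(A)=\sum_{j\in A}\mu_j$, and similarly for other job data. We may assume $n>m$, since otherwise every job can start at its release date. Policies are defined for all vectors of processing times, including those of probability zero.

Let $S_j$ be the start time of job $j$. For additive guarantees, it suffices to bound $\val(\Pi)=\sum_jw_j\E[S_j]$, whose infimum over all policies $\Pi$ is $\OPTS(m)=\OPT(m)-\sum_jw_j\mu_j$. We use three standard facts.
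\begin{enumerate}
\item[(F1)] Under every policy, $S_j$ is independent of $P_j$.
\item[(F2)] If jobs are deleted, or $P_j$ is replaced by $\min\{P_j,T\}$, then any policy can be simulated by sampling the missing values. The expected start times of the remaining jobs do not change.
\item[(F3)] Periods after $\max_jr_j$ in which all machines are idle can be skipped, because they reveal nothing. So we may assume $\E[C_j]\le U:=\max_ir_i+\mu(N)$.
\end{enumerate}

Let $\mathcal T$ be the set of powers of two in $[\min_j\mu_j,\,n^3U]$. For $1\le m'<m$, consider the following LP.
\begin{align}
\text{minimize}\quad&\sum_{j\in N}w_jD_j\notag\\
\text{subject to}\quad&\sum_{j\in A}q_j(T)D_j\ge T\,\E\big[(Z_A(T)-m')_+\big]&&\text{for all }A\subseteq N,\ T\in\mathcal T,\label{lp:count}\\
&\sum_{j\in A}v_j(T)D_j\ge T\Big(\sum_{j\in A}v_j(T)-2m'T\Big)&&\text{for all }A\subseteq N,\ T\in\mathcal T,\label{lp:vol}\\
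&r_j+\mu_j\le D_j\le U&&\text{for all }j\in N.\notag
\end{align}
Like the relaxations in \cite{ASV,MSU}, it comes from inequalities that hold in every realization. The difference is that processing times are cut off at $T$, so no variance term appears.

\begin{theorem}\label{thm:lp}
The LP can be solved in polynomial time, and its value is at most $\OPT(m')$.
\end{theorem}

\begin{proof}
Take a policy for $m'$ machines that satisfies (F3), and fix a realization. All jobs with $S_j\le T<P_j$ are in process at time $T$, so there are at most $m'$ of them. Hence $\sum_{j\in A:\,P_j>T}S_j\ge T(Z_A(T)-m')_+$. The jobs with $S_j\le T$ receive their first $\min\{P_j,T\}$ units of processing within $[0,2T]$. Hence
$$\sum_{j\in A}\min\{P_j,T\}\,S_j\ge T\Big(\sum_{j\in A}\min\{P_j,T\}-2m'T\Big).$$
Taking expectations and using (F1) shows that $D_j=\E[C_j]\ge\E[S_j]$ is feasible.

The right-hand side of \eqref{lp:count} is supermodular in $A$, because $z\mapsto(z-m')_+$ is convex, and it can be evaluated by convolution. The right-hand side of \eqref{lp:vol} is modular. So we can separate by submodular function minimization and apply the ellipsoid method \cite{GLS}.
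\end{proof}

From now on, $D$ is an optimal solution, $B=\sum_jw_jD_j\le\OPT(m')$, and $J_t=\{j:D_j\le t\}$. The next lemma says that the jobs in $J_t$ are unlikely to block the machines for much longer than $t$.

\begin{lemma}\label{lem:tails}
Let $t>0$.
\begin{enumerate}
\item[(i)] For $T\ge4t$, we have $\Pr[Z_{J_t}(T)>m']\le4m't/T$.
\item[(ii)] If $m'=m-1$ and $\alpha=2/(2m-1)$, then $\sum_{j\in J_t}v_j(T)\le128m^2\,T\,(t/T)^\alpha$ for $T\ge t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $J_t\ne\emptyset$, so $t\ge\min_j\mu_j$. Write $Z(T)=Z_{J_t}(T)$ and $\lambda(T)=\E[Z(T)]$. First let $T\ge2t$ be a power of two. If $T\in\mathcal T$, then \eqref{lp:count} gives $\E[(Z(T)-m')_+]\le\lambda(T)\,t/T$. It follows that
\begin{equation}\label{eq:lambda}
\lambda(T)\le2m'\qquad\text{and}\qquad\Pr[Z(T)>m']\le\lambda(T)\,t/T.
\end{equation}
If $T>n^3U$, Markov's inequality gives $\lambda(T)\le n\min\{t,U\}/T\le(t/T)^{2/3}$, and so $\Pr[Z(T)>m']\le\lambda(T)^2\le t/T$. Rounding an arbitrary $T\ge4t$ down to a power of two proves (i).

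For (ii), we claim that $\lambda=\lambda(T)\le16m^2(t/T)^\alpha$ for every power of two $T\ge2t$. This is clear if $T>n^3U$, since $\alpha\le2/3$, and also if $\lambda<2mt/T$. Otherwise, $q_j(T)\le\mu_j/T\le\lambda/(2m)$ for all $j\in J_t$. So we can greedily form $m$ disjoint groups in $J_t$, each with $\sum q_j(T)\ge\lambda/(2m)$. Each group contains a job longer than $T$ with probability at least $1-e^{-\lambda/(2m)}\ge\lambda/(4m)$. By \eqref{eq:lambda}, $(\lambda/(4m))^m\le\lambda t/T$, which implies the claim. Consequently, $\lambda(y)\le32m^2(t/y)^\alpha$ for all real $y\ge4t$.

Next, $\sum_{j\in J_t}v_j(t)\le16mt$. This is trivial for $t>U$, and otherwise it follows from \eqref{lp:vol} with $A=J_t$ and the power of two in $[2t,4t)$. Since $v_j(T)=\int_0^Tq_j(y)\,dy$ and $v_j(4t)\le4v_j(t)$, we get $\sum_{j\in J_t}v_j(T)\le64mt+96m^2t^\alpha T^{1-\alpha}$, which gives (ii).
\end{proof}

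\section{A Near-Optimal Policy for Many Machines}\label{sec:many}

\begin{theorem}\label{thm:many}
If $m$ exceeds an absolute constant, then one can compute in polynomial time a policy for $m$ machines of cost at most $\OPT(m)+O(m^{-1/10})\,\OPT(m')$, where $m'=m-\lceil m^{9/10}\rceil$.
\end{theorem}

The policy draws a \emph{target time} $t_j\ge r_j$ for every job in advance. Number the jobs so that $t_1\le\dots\le t_n$, and let $z_0=0$. Job $j$ is started at $S_j=t_j+z_j$, where $z_j\ge z_{j-1}$ is smallest such that a machine is free. We first bound the delay $z_j$ by the congestion that would arise if all jobs started on target.

\begin{lemma}\label{lem:delay}
Let $V_j(y)=|\{i<j:t_i\le y<t_i+P_i\}|$. In every realization,
$$z_j\le\int_0^\infty\big(V_j(y)-m+1\big)_+\,dy.$$
\end{lemma}

\begin{proof}
Let $f_i=z_i-z_{i-1}$, and consider $i\le j$ with $f_i>0$. The same $m$ jobs are in process throughout $[S_i-f_i,S_i)$. Call them the blockers of $i$. One of them completes exactly at $S_i$. Every blocker $l$ satisfies $t_l\le t_i$, $z_l\le z_{i-1}$, and $t_l+z_l+P_l\ge t_i+z_i$. Hence it is counted in $V_j(y)$ for all $y\in[t_i,t_i+f_i)$.

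Suppose that $y$ lies in $s\ge1$ of these intervals, with indices $i_1<\dots<i_s$. Then $S_{i_1}<\dots<S_{i_s}$. The blockers that complete at $S_{i_1},\dots,S_{i_{s-1}}$ and the $m$ blockers of $i_s$ are therefore distinct, so $s\le V_j(y)-m+1$. Integrating over $y$ bounds $z_j=\sum_{i\le j}f_i$.
\end{proof}

The targets come from a time-indexed LP. Let
$$\delta=1/\lceil m^{1/10}\rceil,\qquad\beta=\delta^4,\qquad\sigma=\beta^{1/\beta},$$
so that $m'\le(1-\delta)m$. A \emph{grid point} is an integer power of $1+\beta$. Let $g^*$ be the smallest grid point that is at least $U/\beta$, and let $I_g=[(1-\delta-\beta)g,\,g]$. There is a variable $x_{jg}\ge0$ for each job $j$ and each grid point $g$ with $\max\{r_j,\sigma D_j\}\le g\le g^*$. We minimize $\sum_{j,g}w_jg\,x_{jg}$ subject to $\sum_gx_{jg}=1$ for all $j$ and
\begin{equation}\label{lp:window}
\sum_{j,g}x_{jg}\,\E\big|[g,g+P_j)\cap I_{g'}\big|\le\big((1-\delta^2)\delta+6\beta\big)\,mg'
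\end{equation}
for all grid points $g'\in[\sigma\min_jD_j,\,2g^*]$. This LP has polynomial size, and its coefficients are differences of values of $v_j$. The restriction $g\ge\sigma D_j$ will keep jobs from blocking machines long before they are due.

\begin{lemma}\label{lem:window}
The time-indexed LP has value at most $\OPTS(m)+O(\delta)\,\OPT(m')$.
\end{lemma}

\begin{proof}
Take a policy for $\ell\le m$ machines. Independently of everything else, draw $Y_j$ uniformly from $\{\beta^iD_j:i=1,\dots,1/\beta\}$. Round $S_j+Y_j$ up to a grid point, cap the result at $g^*$, and call it $G_j$. Then $G_j$ is independent of $P_j$, lies in the permitted range, and satisfies $\E[G_j]\le(1+\beta)(\E[S_j]+\beta D_j)$.

Let $x_{jg}=\Pr[G_j=g]$. Only jobs with $G_j<g'$ contribute to the left-hand side of \eqref{lp:window}, and we distinguish three kinds.
\begin{itemize}
\item Capped jobs contribute only if $g'>g^*$, and then at most $\mu(N)\le\beta g'$.
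\item Uncapped jobs with $Y_j\le\beta g'$ satisfy $0\le G_j-S_j\le2\beta g'$. Their contribution is at most the work that the policy does in $[(1-\delta-3\beta)g',g']$, which is at most $\ell(\delta+3\beta)g'$.
\item The remaining jobs have $S_j\le g'$ and $\beta g'<Y_j\le g'$. The second condition has probability at most $\beta$, and $\sum_{j:S_j\le g'}\min\{P_j,g'\}\le2mg'$. So they contribute at most $2\beta mg'$.
\end{itemize}
The total is at most $(\ell\delta+6\beta m)g'$. Apply this to near-optimal policies for $\ell=m$ and $\ell=m'$, and mix the two vectors with coefficients $1-\delta$ and $\delta$. The mixture satisfies \eqref{lp:window}. The bound on its value follows because $B$ and $\OPTS(m)$ are at most $\OPT(m')$.
\end{proof}

Let $x$ be optimal. Independently for all jobs, draw $G_j$ with $\Pr[G_j=g]=x_{jg}$, draw $\theta_j$ uniformly from $[1-\delta,1]$, and set $t_j=G_j/\theta_j$.

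\begin{lemma}\label{lem:occupancy}
For every $y\ge0$, we have $\sum_j\Pr[t_j\le y<t_j+P_j]\le(1-\delta^2/2)m$.
\end{lemma}

\begin{proof}
The sum vanishes for $y<\sigma\min_jD_j$ and is non-increasing for $y\ge g^*/(1-\delta)$. For the other $y$, let $g'\le2g^*$ be the smallest grid point that is at least $y$. The event $t_j\le y<t_j+P_j$ implies $\theta_jy\in[G_j,G_j+P_j)$, and $\theta_jy$ is uniform on $[(1-\delta)y,y]\subseteq I_{g'}$. So the sum is at most the left-hand side of \eqref{lp:window} divided by $\delta y$. This is at most $(1-\delta^2+6\delta^3)(1+\delta^4)m$, and $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Fix a job $j$ and condition on $t_j=t$. We show that $\E[z_j]\le2\delta t$. Then $\E[S_j]\le\frac{1+2\delta}{1-\delta}\E[G_j]$, and Lemma~\ref{lem:window} completes the proof. We split the integral in Lemma~\ref{lem:delay} at
$$y_0=\frac{8mKt}{\sigma},\qquad\text{where}\quad K=\Big(\frac{32m^2}{\sigma\delta^2}\Big)^{2/\delta}.$$

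For $y\le y_0$, we use Lemma~\ref{lem:occupancy}. It shows that $V_j(y)$ is at most a sum of independent indicators with mean at most $(1-\delta^2/2)m$. With $\vartheta=\delta^2/4$, the inequalities $(z)_+\le e^{\vartheta z}/\vartheta$ and $e^\vartheta-1\le\vartheta+\vartheta^2$ give
$$\E\big[(V_j(y)-m+1)_+\big]\le8\delta^{-2}e^{-\delta^4m/16}.$$
Since $\delta^4m=\Omega(m^{3/5})$ and $\ln(y_0/t)=O(\delta^{-5}\ln m)=O(m^{1/2}\ln m)$, this range contributes at most $\delta t$ for large $m$.

Now let $y\ge y_0$. Every job $i$ that precedes $j$ has $\sigma D_i\le t_i\le t$. Hence $V_j(y)\le Z:=Z_{J_{t/\sigma}}(y/2)$, and Lemma~\ref{lem:tails}(i) gives
$$\Pr[Z\ge m'+1]\le p:=\frac{8mt}{\sigma y}\le\frac12.$$
For a sum $Z$ of independent indicators, the sequence $\Pr[Z\ge i]$ is log-concave \cite{KG}. It equals $1$ at $i=0$, so $\Pr[Z\ge i]\le p^{i/(m'+1)}$ for $i\ge m'+1$. Because $m/(m'+1)\ge1+\delta/2$,
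$$\E[(Z-m+1)_+]=\sum_{i\ge m}\Pr[Z\ge i]\le\frac{p^{1+\delta/2}}{1-2^{-1/m}}\le2m\,p^{1+\delta/2}.$$
The integral of this bound over $y\ge y_0$ is $32m^2tK^{-\delta/2}/(\sigma\delta)=\delta t$.
\end{proof}

\section{An Approximation Scheme for a Fixed Number of Machines}\label{sec:few}

With few machines, the number of busy machines is not concentrated, and the policy has to react to individual outcomes.

\begin{theorem}\label{thm:few}
For $m\ge2$ and $\varepsilon>0$, one can compute in time $f(m,\varepsilon)\cdot\poly$ a policy for $m$ machines of cost at most $\OPT(m)+\varepsilon\,\OPT(m-1)$. Here $f$ is a computable function.
\end{theorem}

Call an instance \emph{bounded} if $r_j\le1$ and $P_j\le1$ for all $j$, $\mu(N)\le1$, and $w(N)\le1$. Then $\OPTS(m)\le2$. The coefficients of variation are still unrestricted, and rare outcomes of many small jobs may together dominate the cost. We first solve bounded instances up to an additive error, and then reduce the general case to them.

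\begin{theorem}\label{thm:bounded}
Let $1/\xi\ge10$ be an integer. For a bounded instance, one can compute in time $f(m,\xi)\cdot\poly$ a policy $\Pi$ with $\val(\Pi)\le\OPTS(m)+O(\xi)$.
\end{theorem}

\subsection{A Game for Bounded Instances}

Let $H=1/\xi$, $a_0=\xi^2$, and $a_{i+1}=a_i^{11}$. The numbers $\sum_j(v_j(a_i)-v_j(a_{i+1}))$ for $i=0,\dots,H-1$ add up to at most $1$. So we can choose $a=a_i$ and $b=a^{11}$ with
\begin{equation}\label{eq:gap}
\sum_{j\in N}\big(v_j(a)-v_j(b)\big)\le\xi.
\end{equation}
Note that $aH\le\xi$. Set $u=a^4$, $\eta=a^5$, and $h=H/u$. For each job, define
$$L_j=\big\lceil(P_j-a)_+/u\big\rceil\le h,\qquad q_j=q_j(a),\qquad d_j=v_j(b)>0,\qquad x_j=w_j+d_j+q_j.$$
A job is \emph{long} if $L_j\ge1$, and \emph{short} otherwise. We have $q(N)\le1/a$ and $x(N)\le2/a$.

The \emph{game} has one player and rounds $t=1,\dots,h$, each of which stands for $u$ time units. Let $m_t$ be the number of unoccupied machines in round $t$. The player chooses a \emph{batch}, which is a possibly empty set $Q$ of jobs that have not been batched before and satisfies
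\begin{equation}\label{eq:batch}
r_j\le tu\ \text{ for all }j\in Q,\qquad d(Q)\le m_tu,\qquad\text{and}\qquad|Q|\le1\ \text{ or }\ x(Q)\le a^2.
\end{equation}
The player then sees which jobs of $Q$ are long. If two or more are long, the game is \emph{aborted}. If exactly one job $j$ is long, it occupies a machine in rounds $t+1,\dots,t+L_j$, and $L_j$ is revealed only at the end of the last of these rounds.

A job batched in round $t$ is charged $w_j(t-1)u$, and a job that is never batched is charged $w_jH$. The \emph{value} of a strategy is the expected total charge. A batch is \emph{cautious} if it is empty or $d(Q)\le m_tu-\eta$, and a strategy is cautious if all its batches are.

A batch with at least two jobs causes an abort with probability at most $q(Q)^2\le a^2q(Q)$. Hence every strategy is aborted with probability at most $a$.

\begin{lemma}\label{lem:lower}
Some cautious strategy has value at most $\OPTS(m)+O(\xi)$.
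\end{lemma}

\begin{proof}
Let $\Pi$ be a policy with $\val(\Pi)\le\OPTS(m)+\xi$. The player draws the random choices of $\Pi$ in advance. For each job it also draws an independent seed that, together with $L_j$, determines a sample of $P_j$ from its conditional distribution given $L_j$. Thus the player knows from the start what $P_j$ is if $j$ is short (say $0$ if this is impossible), and knows $P_j$ once $L_j$ is revealed.

Consider the run of $\Pi$ on these processing times, and order the jobs as $\Pi$ starts them. The player maintains a time $s$, initially $0$, and a prefix $A$ of this order, initially empty. Jobs in $A$ start at or before $s$, and all others at or after $s$. At the beginning of round $t$, the following will hold.
\begin{enumerate}
\item[(a)] We have $s\le(t-1)u$. All jobs in $A$ have been batched, and all batched jobs outside $A$ are short.
\item[(b)] Every long job $j$ batched in a round $t'<t$ satisfies $s-S_j\le(t-1-t')u$.
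\end{enumerate}
If a job as in (b) still occupies a machine in round $t$, then $P_j>a+(t-t'-1)u\ge(t-t')u$. So under $\Pi$ it is in process until after $s+u$. The processing times of all other batched jobs are known. Let $u'=u-4\eta$. The player can therefore compute how $\Pi$ would continue until time $s+u'$ if all unbatched jobs were short.

List the unbatched jobs that $\Pi$ would start before $s+u'$, in order. They satisfy $r_j\le tu$, and if there are any, then $m_t\ge1$. The player chooses the longest prefix $Q$ of the list that is a cautious batch. A single job always qualifies, as $d_j\le b\le u-\eta$. Unless the game is aborted, there are three cases.
\begin{enumerate}
\item All jobs of $Q$ are short, and $Q$ is the whole list. Then the computed continuation is the true one. Increase $s$ by $u'$, and add all jobs started before this time to $A$.
\item Some $j\in Q$ is long. The continuation is true up to the start of $j$. Set $s=S_j$, and extend $A$ up to and including $j$.
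\item All jobs of $Q$ are short, and the list continues with a job $j'$. The continuation is true up to the start of $j'$. Set $s=S_{j'}$, and extend $A$ up to but excluding $j'$.
\end{enumerate}
Each case preserves (a) and (b). Case~2 occurs at most $1/a$ times in expectation. In Case~3, the job $j'$ is batched in the next round, so no job plays this role twice. Hence Case~3 occurs with $x(Q)+x_{j'}>a^2$ at most $2x(N)/a^2\le4/a^3$ times.

The only other reason for Case~3 is $d(Q)+d_{j'}>m_tu-\eta$. Let $W$ be the segment of the start order from the end of the old prefix $A$ up to and including $j'$. Its jobs start in $[s,s+u')$ on at most $m_t$ machines. On each machine, all but the last of them also complete in this interval. So $\sum_{j\in W}\min\{P_j,b\}\le m_t(u'+b)$, and
$$\sum_{j\in W}\big(d_j-\min\{P_j,b\}\big)>m_t(4\eta-b)-\eta\ge2\eta.$$
The partial sums of $d_j-\min\{P_j,b\}$ along the start order form a martingale, because $\Pi$ is non-anticipatory. Its final variance is at most $b\,d(N)\le b$. By Kolmogorov's inequality, it leaves $[-\eta,\eta]$ with probability at most $b/\eta^2=a$.

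Suppose that it stays in this range and that the game is not aborted. As long as $j$ is unbatched, we have $s\le S_j$, so Case~1 has occurred at most $S_j/u'$ times. Thus $j$ is charged at most $w_ju(S_j/u'+\rho)$, where $\rho$ counts the rounds in Cases~2 and~3. The two excluded events have probability at most $2a$, and the total charge never exceeds $H$. The value is therefore at most
$$\frac{\val(\Pi)}{1-4a}+u\Big(\frac1a+\frac4{a^3}\Big)+2aH\le\OPTS(m)+O(\xi).\qedhere$$
\end{proof}

\begin{lemma}\label{lem:upper}
A strategy of value $V$ yields a policy $\Pi$ with $\val(\Pi)\le(1+3\xi)V+O(\xi)$.
\end{lemma}

\begin{proof}
The policy plays the rounds consecutively, beginning at time $u$. In round $t$, it list-schedules the batch $Q$ on the $m_t$ unoccupied machines. A job is recognized as long when it has run for time $a$ without completing, and from then on no further job of $Q$ is started. The round ends once every job started in it has completed or has been recognized as long, but it lasts at least $u$.

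For each job of $Q$ that was not started, the policy reports an independent sample of its outcome to the strategy. Whether a job is started is decided before anything is known about it, so the reported outcomes have the distribution prescribed by the game. A long job from round $t$ has either completed or run for at least $a+lu$ by the end of round $t+l$. So the policy knows in time whether $L_j=l$, and in that case the machine is free. Release dates are met, since round $t$ begins no earlier than $tu$. After the game, the policy waits one time unit, so that all machines are idle and all jobs are released. It then runs the remaining jobs on one machine.

Let $e_j=\min\{P_j,a\}-\min\{P_j,b\}$. By the usual makespan bound for list scheduling, applied to the lengths $\min\{P_j,a\}$, a round lasts at most
$$u+\Big|\sum_{j\in Q}\min\{P_j,b\}-d(Q)\Big|+b+2\sum_{j\in Q}e_j.$$
Given the past, the second term has expectation at most $\sqrt b$. Let $Y$ be the total time by which the rounds exceed $u$. By \eqref{eq:gap}, $\E[Y]\le h(\sqrt b+b)+2\xi=O(\xi)$.

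A job started in round $t$ has $S_j\le(t+1)u+Y$. Conditioned on the history of the game, any other job has expected start time at most $H+3+Y=(1+3\xi)H+Y$. Such a job is charged $w_jH$ unless it was batched without being started. That happens only in batches of weight at most $a^2$ that contain a long job. These jobs have expected total weight at most $a^2q(N)\le a$, and so they add only $O(\xi)$.
\end{proof}

\subsection{Solving the Game}

The game has a bounded number of rounds but exponentially many states. We reduce their number by bundling similar jobs.

\begin{lemma}\label{lem:solve}
In time $f(m,\xi)\cdot\poly$, one can compute a strategy whose value exceeds that of any cautious strategy by at most $O(\xi)$.
\end{lemma}

\begin{proof}
Let $\gamma=a^2/h\le\eta$, $G=h(1+1/\gamma)^{h+2}$, and $\theta=a^2/(Gh)$. Call $j$ \emph{tiny} if $x_j\le\theta$. Its \emph{profile} is the vector
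$$\big(w_j,\ d_j,\ \Pr[L_j=1],\ \dots,\ \Pr[L_j=h]\big)\big/x_j,$$
with all entries rounded down to multiples of $\gamma$. Tiny jobs form a \emph{class} if they have the same profile and become available in the same round. There are at most $G$ classes.

In the \emph{rounded game}, the weight of a tiny job and its probabilities $\Pr[L_j=l]$ for $l\ge1$ are replaced by $x_j$ times the corresponding profile entries. The rules \eqref{eq:batch} keep the original numbers. The total weight changes by at most $\gamma x(N)\le2a$, and the joint distribution of the outcomes changes by at most $h\gamma x(N)\le2a$ in total variation. So the value of every strategy changes by $O(aH)=O(\xi)$, and we may work in the rounded game. There, a job $j$ of class $c$ is long with probability $\lambda_cx_j$ for some $\lambda_c\le1$. Given that it is long, the distribution of $L_j$ depends only on $c$.

Cut each class greedily into \emph{bundles} with total $x$ in $(\theta,2\theta]$, except possibly for one smaller bundle. Every job that is not tiny is a bundle by itself. There are at most $2/(a\theta)+G$ bundles. A strategy is \emph{bundled} if all its batches are unions of bundles. For such strategies, a state consists of the round, the set of unbatched bundles, and the age and bundle of each job that occupies a machine. The numbers of states and actions depend only on $m$ and $\xi$, and the transition probabilities are computable in polynomial time. Backward induction thus finds an optimal bundled strategy. In situations of probability zero, it plays empty batches.

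It remains to imitate a cautious strategy by a bundled one. The latter simulates the former. When the simulated strategy chooses $Q$, we choose the batch $Q'$ that consists of the non-tiny jobs of $Q$ and, for each class $c$, a maximal set of unbatched bundles with $x(Q'\cap c)\le x(Q\cap c)$. We never use more of a class than the simulation does, so enough of it is left, and
$$x(Q\cap c)-2\theta\le x(Q'\cap c)\le x(Q\cap c).$$
If $Q$ is empty or a single non-tiny job, then $Q'=Q$. Otherwise, $x(Q')\le x(Q)\le a^2$ and $d(Q')\le d(Q)+\gamma\le m_tu$. So $Q'$ satisfies \eqref{eq:batch}.

Non-tiny jobs get their real outcomes in the simulation. For the classes, we use Le Cam's inequality \cite{LeCam}: a sum of independent indicators with means $p_i$ is within total variation distance $\sum p_i^2$ of the Poisson distribution with mean $\sum p_i$. Poisson distributions whose means differ by at most $2\theta$ are within distance $2\theta$. Hence the numbers of long jobs in $Q\cap c$ and in $Q'\cap c$ can be coupled to agree, except with probability $2\theta x(Q\cap c)+2\theta$.

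After observing our own number, we draw the simulated one from this coupling, and then the identities of the simulated long jobs from their conditional distribution. If all numbers agree, then both games are aborted or neither is. In the latter case, a simulated long job takes the value $L_j$ of its real counterpart, which has the right distribution and is revealed at the right time. If some numbers disagree, we play empty batches from then on.

A disagreement ever occurs with probability at most $2\theta x(N)+2\theta Gh=O(a)$. Without one, our unbatched weight always exceeds that of the simulation by at most $2\theta Gh=O(a)$. The total loss is $O(aH)=O(\xi)$.
\end{proof}

Lemmas~\ref{lem:lower}, \ref{lem:upper}, and~\ref{lem:solve} together prove Theorem~\ref{thm:bounded}.

\subsection{Proof of Theorem~\ref{thm:few}}

Solve the LP of Section~\ref{sec:lp} with $m'=m-1$, and let $\alpha=2/(2m-1)$. Constants hidden in $O_m(\cdot)$ depend only on $m$. By Lemma~\ref{lem:tails}(ii),
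\begin{equation}\label{eq:onelong}
\Pr[P_j>y\text{ for some }j\in J_t]=O_m\big((t/y)^\alpha\big)\qquad\text{for }y\ge t.
\end{equation}
Given a schedule, let $F(t)$ be the total time during which all $m$ machines process jobs from $J_t$. The next lemma is where we gain from having solved the LP for one machine fewer: the exponent $\alpha m$ exceeds $1$.

\begin{lemma}\label{lem:busy}
For every policy, every $t>0$, and every event $\mathcal E$,
$$\E\big[(t+F(t))\,\mathbf 1_{\mathcal E}\big]=O_m\big(t\,\Pr[\mathcal E]^{1/(2m)}\big).$$
\end{lemma}

\begin{proof}
Let $y\ge t$ and $X_j=\min\{P_j,y\}/y$. If $F(t)>y$, then on each machine the $X_j$ of the jobs from $J_t$ add up to at least $1$. Multiplying these $m$ sums shows that $\sum_{A\subseteq J_t,\,|A|=m}\prod_{j\in A}X_j\ge1$. By Markov's inequality, independence, and Lemma~\ref{lem:tails}(ii),
$$\Pr[F(t)>y]\le\Big(\sum_{j\in J_t}\E[X_j]\Big)^m=O_m\big((t/y)^{1+1/(2m-1)}\big).$$
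With $p=\Pr[\mathcal E]>0$, the expectation in question is at most $(t+y)p+\int_y^\infty\Pr[F(t)>z]\,dz$. Choose $y=t\,p^{-(2m-1)/(2m)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Assume $\varepsilon\le1$. We use large integers $K$, $k$, $\Lambda$, and $1/\xi$, which will be chosen in this order.

For an offset $s\in\{0,\dots,k-1\}$, let $T_\nu=2^{s+\nu k}$ for $\nu\in\mathbb Z$. \emph{Block} $\nu$ is the set $N_\nu=\{j:T_\nu<D_j\le T_{\nu+1}\}$. Let $\nu(j)$ be the block of job $j$, and let $\omega_\nu$ be the total weight of the blocks after $\nu$. The average of $T_{\nu(j)}$ over all offsets is at most $2D_j/k$. So we can fix $s$ such that
\begin{equation}\label{eq:shift}
\Theta:=\sum_jw_jT_{\nu(j)}\le\frac{2B}{k}.\qquad\text{Note that}\quad\sum_\nu\omega_\nu T_{\nu+1}\le2\Theta.
\end{equation}

Truncate the processing times of a nonempty block $\nu$ at $\Lambda T_{\nu+1}$. Measure time in units of $\Lambda T_{\nu+1}$ and weight in units of $w(N_\nu)$. By Lemma~\ref{lem:tails}(ii), this gives a bounded instance if $\Lambda^\alpha\ge128m^2$. Let $\Pi_\nu$ be the policy of Theorem~\ref{thm:bounded} for it. In the original units, (F2) and $T_{\nu(j)+1}\le2^kD_j$ give
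\begin{equation}\label{eq:blocks}
\sum_\nu\val(\Pi_\nu)\le\OPTS(m)+O(\xi\Lambda2^k)\,B.
\end{equation}

Our policy treats the nonempty blocks in increasing order. For block $\nu$, it performs three steps.
\begin{enumerate}
\item Wait until all machines are idle, but for at most $KT_\nu$ time units.
\item If all machines are idle, run $\Pi_\nu$ with its clock starting now. Stop as soon as the unstarted jobs of the block have weight at most $\omega_\nu/\varepsilon$, or some job has run for $\Lambda T_{\nu+1}$ without completing.
\item Start the remaining jobs of the block in non-decreasing order of $D_j$. Each one starts as soon as a machine is free and time $D_j$ has been reached.
\end{enumerate}
The next block begins when all jobs of block $\nu$ have been started.

Let $\hat S_j$ be the start time of $j\in N_\nu$ when $\Pi_\nu$ is run to the end on the truncated processing times, on its own clock. Let $\tau_\nu$ be the duration of Step~2. During Step~2 we follow that run, and weight more than $\omega_\nu/\varepsilon$ is still unstarted. Hence
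\begin{equation}\label{eq:linger}
\omega_\nu\tau_\nu\le\varepsilon\sum_{j\in N_\nu}w_j\hat S_j.
\end{equation}

We account for the time before a job $j\in N_\nu$ starts. All executions of Step~1 up to then take at most $2KT_\nu$. Step~2 of the earlier blocks takes $\sum_{\nu'<\nu}\tau_{\nu'}$. During Step~3 of an earlier block, either time $T_\nu$ has not been reached or all machines are busy with jobs from $J_{T_\nu}$. So these steps take at most $T_\nu+F(T_\nu)$, which has expectation $O_m(T_\nu)$. Step~2 of block $\nu$ contributes at most $\hat S_j$. Weighting these terms, summing over $j$, and using \eqref{eq:linger}, we get at most
$$(1+\varepsilon)\sum_\nu\val(\Pi_\nu)+O_m(K\Theta).$$

What remains is the time that jobs wait in Step~3 of their own block. We bound its weighted expectation by Lemma~\ref{lem:busy} in each of three cases.
\begin{itemize}
\item \emph{Step~2 was skipped.} Then some job of $J_{T_\nu}$ is longer than $KT_\nu$, which has probability $O_m(K^{-\alpha})$ by \eqref{eq:onelong}. All jobs started before $j$ belong to $J_{D_j}$, so $j$ waits at most $D_j+F(D_j)$. The total is $O_m(K^{-\alpha/(2m)})\,B$.
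\item \emph{Step~2 was stopped by the weight condition.} Jobs of total weight at most $\omega_\nu/\varepsilon$ wait at most $T_{\nu+1}+F(T_{\nu+1})$. By \eqref{eq:shift}, the total is $O_m(\Theta/\varepsilon)$.
\item \emph{Step~2 was stopped by a job longer than $\Lambda T_{\nu+1}$.} This has probability $O_m(\Lambda^{-\alpha})$, and each job again waits at most $T_{\nu+1}+F(T_{\nu+1})$. The total is $O_m(2^k\Lambda^{-\alpha/(2m)})\,B$.
\end{itemize}
With \eqref{eq:shift} and \eqref{eq:blocks}, our policy $\Pi$ satisfies
$$\val(\Pi)\le(1+\varepsilon)\OPTS(m)+O_m\Big(K^{-\alpha/(2m)}+\frac{K+1/\varepsilon}{k}+2^k\Lambda^{-\alpha/(2m)}+\xi\Lambda2^k\Big)B.$$
Choose $K$, $k$, $\Lambda$, and $\xi$ in turn, depending only on $m$ and $\varepsilon$, so that the coefficient of $B$ is at most $\varepsilon$. Both $\OPTS(m)$ and $B$ are at most $\OPT(m-1)$, so replacing $\varepsilon$ by $\varepsilon/2$ proves the theorem.
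\end{proof}

\section{Multiplicative Guarantees and Further Results}\label{sec:further}

We first turn the additive bounds into an approximation scheme with extra machines.

\begin{corollary}\label{cor:extra}
Let $\varepsilon\in(0,1]$ and $m\ge1$. For arbitrary distributions, weights, and release dates, a policy of cost at most $(1+\varepsilon)\OPT(m)$ can be computed
\begin{enumerate}
\item[(i)] for $m+1$ machines, in time $f(m,\varepsilon)\cdot\poly$, and
\item[(ii)] for $m+\lceil2m^{9/10}\rceil$ machines, in time $f(\varepsilon)\cdot\poly$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), apply Theorem~\ref{thm:few} with $m+1$ machines. For (ii), use (i) if $m\le C\varepsilon^{-10}$, where $C$ is a large absolute constant. Otherwise, $m^+=m+\lceil2m^{9/10}\rceil$ satisfies $m^+-\lceil(m^+)^{9/10}\rceil\ge m$, and Theorem~\ref{thm:many} applies with $m^+$ machines.
\end{proof}

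The optimum cannot be sensitive at many values of $m$ simultaneously. So the extra machines are usually unnecessary.

\begin{corollary}\label{cor:most}
Fix any set of $n\ge2$ jobs and an integer $M$. For all but $O(M^{9/10}\log n)$ values of $m\le M$, the policy of Theorem~\ref{thm:many} for $m$ machines costs at most $(1+O(m^{-1/10}))\OPT(m)$.
\end{corollary}

\begin{proof}
Scheduling the jobs on one machine in order of $r_j+\mu_j$ shows that $\OPT(1)\le(n+1)\sum_jw_j(r_j+\mu_j)$, and this sum is a lower bound on every $\OPT(i)$. So the non-negative numbers $\rho_i=\ln(\OPT(i-1)/\OPT(i))$, $i\ge2$, add up to at most $\ln(n+1)$. With $m'=m-\lceil m^{9/10}\rceil$, we have $\ln(\OPT(m')/\OPT(m))=\sum_{m'<i\le m}\rho_i$. Each $\rho_i$ occurs in this sum for at most $\lceil M^{9/10}\rceil$ values of $m\le M$. Hence $\OPT(m')>e\,\OPT(m)$ for at most $\lceil M^{9/10}\rceil\ln(n+1)$ values. For all other $m$ above an absolute constant, Theorem~\ref{thm:many} gives the claim.
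\end{proof}

A mild condition on the distributions rules out sensitivity altogether. It permits infinite variance. It also holds with $\kappa=2+\Delta$ in the setting of \cite{ASV,MSU}, since the Cauchy--Schwarz inequality gives $\mu_j^2\le v_j(\mu_j)\,\E[P_j+P_j^2/\mu_j]$.

\begin{corollary}\label{cor:kappa}
If $m\ge2$ and $\E[\min\{P_j,\mu_j\}]\ge\mu_j/\kappa$ for all $j$, then a policy for $m$ machines of cost at most $(1+\varepsilon)\OPT(m)$ can be computed in time $f(\kappa/\varepsilon)\cdot\poly$.
\end{corollary}

\begin{proof}
Take any policy for $m$ machines, and let $c_j=\E[C_j]$ and $A=\{j:c_j\le t\}$. Each $j\in A$ starts by time $2t$ with probability at least $1/2$. By (F1), it receives expected processing at least $\mu_j/(2\kappa)$ before time $3t$. So $\mu(A)\le6\kappa mt$. List scheduling in order of $c_j$ on $m'\ge m/2$ machines thus completes $j$ by expected time $(2+12\kappa)c_j$. Hence $\OPT(m')=O(\kappa)\OPT(m)$. Use Theorem~\ref{thm:few} with accuracy $\Theta(\varepsilon/\kappa)$ if $m=O((\kappa/\varepsilon)^{10})$, and Theorem~\ref{thm:many} otherwise.
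\end{proof}

Finally, extra machines alone do not rescue WSEPT. Take $\ell\ge2$ deterministic jobs of length $1$ and weight $2$. For a large integer $W$, add $W^2$ jobs of weight $1/W$ that have length $W^3$ with probability $W^{-4}$ and length $0$ otherwise. On at most $\ell$ machines, WSEPT starts the deterministic jobs first and costs at least $W$. Now list-schedule the random jobs first, on just two machines. If $Z$ of them have positive length, they all start by time $W^3(Z-1)_+$, and the deterministic jobs complete at most $\ell$ later. Since $\E[(Z-1)_+]\le W^{-4}$, we get $\OPT(2)=O(\ell^2)$. In particular, WSEPT loses a factor $\Omega(\Delta^{1/4})$ for every fixed $m\ge2$, which answers a question raised in \cite{ASV,JS}.

\section{Discussion}

Earlier LP-based analyses control long outcomes through second moments, and this is how $\Delta$ enters their guarantees. Our LP controls them through the optimum for slightly fewer machines. A policy for $m'$ machines bounds the probability of blocking those machines until time $T$ by a multiple of $1/T$, which just fails to be integrable. With more machines, the exponent rises above $1$. Very long blockings then contribute only an $\varepsilon$-fraction of $\OPT(m')$, and what remains is handled by concentration or by dynamic programming.

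Several questions remain. The function $f$ is a tower of exponentials, and Theorem~\ref{thm:many} applies only to very large $m$, so neither algorithm is practical. We have not optimized the exponent $9/10$. The rounding in Section~\ref{sec:many} needs slack beyond the fluctuations of order $\sqrt m$ in the number of busy machines, so going below $\sqrt m$ extra machines would seem to require a different idea. We do not know whether a single extra machine yields a polynomial-time approximation scheme when $m$ is part of the input.

\end{document}
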